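\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sM}{\mathcal M}
\newcommand{\sG}{\mathcal G}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frd}{\mathfrak d}
\newcommand{\fB}{\mathfrak B}
\newcommand{\be}{\mathbf e}
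\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Subadjunction on centers of perfectoid purity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mixed characteristic version of Kawamata's subadjunction theorem. It holds for centers of perfectoid purity of any codimension, in any dimension and any residue characteristic. We also obtain a canonical bundle formula for Fano fibrations. Neither proof needs resolution of singularities beyond dimension two.
\end{abstract}
\maketitle

\section{Introduction}

Many inductive arguments in birational geometry create a log canonical center and then restrict to it. In characteristic $0$, the restriction step is Kawamata's subadjunction theorem \cite{Kaw}. Let $(X,\Delta)$ be a projective log canonical pair that becomes klt when $\Delta$ is decreased, let $W$ be a minimal log canonical center, and let $H$ be ample. Then for rational $\varepsilon>0$,
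\[
(K_X+\Delta+\varepsilon H)|_W\sim_\Q K_W+\Delta_W
\]
for some klt pair $(W,\Delta_W)$. See \cite{Amb,FG} for refinements and for the related canonical bundle formula. In characteristic $p>0$, minimal log canonical centers need not even be normal \cite{CT}. Schwede replaced them by centers of $F$-purity and proved an adjunction formula for those \cite{Sch}.

In mixed characteristic, Fayolle \cite{Fay} introduced centers of perfectoid purity, building on \cite{BMPc}. There are finitely many of them in a complete perfectoid pure local ring, and the minimal one is normal. Adjunction formulas, however, have been available only for divisors \cite{MSTWW,BMPa,CFM}, and neither classical proof extends to higher codimension. Kawamata's argument is Hodge-theoretic and gives no control along the special fiber. Schwede's argument identifies a map $F^e_*\sO_W\to\sO_W$ with a section of $(1-p^e)K_W$, and a map out of a perfectoid algebra has no such description. The goal of this paper is to prove subadjunction in every codimension.

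Let $V$ be a complete DVR of mixed characteristic $(0,p)$ with perfect residue field. We work in the direct analog of Kawamata's setting, with klt replaced by BCM-regular \cite{MS}, a condition on the completed local rings at closed points.

\begin{setting}\label{setting}
$X$ is a normal integral scheme, flat and projective over $V$. The $\Q$-divisors $\Delta\ge D\ge0$ are such that $K_X+\Delta$ and $D$ are $\Q$-Cartier, and $(X,\Delta-\delta D)$ is BCM-regular for all rational $0<\delta\le1$.
\end{setting}

For instance, $X$ could be regular and $\Delta=D$ a divisor taken at its BCM threshold. Let $\sO^+$ be the absolute integral closure of $\sO_X$. The pair determines a collection of maps $\mu\colon\sO^+\to\sO_X(M)$, with $M$ Cartier: those that tolerate poles along $\Delta-\delta D$ for every $\delta>0$ (Proposition \ref{system of pair}). Following \cite{Fay}, we call an integral closed subscheme $W$ a \emph{center of perfectoid purity} if
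\[
\mu\big(f^{1/p^e}\sO^+\big)\subset I_W\cdot\sO_X(M)
\]
for all such $\mu$, all $e$, and all local sections $f$ of $I_W$. Every log canonical center is one (Proposition \ref{lc centers}).

\begin{thmA}[Theorem \ref{main}, Proposition \ref{system of pair}]
In Setting \ref{setting}, let $W$ be a center of perfectoid purity with normalization $W^N$. For every ample divisor $H$ on $X$ and every rational $\varepsilon>0$, there is an effective $\Q$-divisor $\Delta_W$ with
\[
(K_X+\Delta+\varepsilon H)|_{W^N}\sim_\Q K_{W^N}+\Delta_W
\]
such that, at every point not lying on a strictly smaller center, $W$ is normal and $(W,\Delta_W)$ is klt. In particular, if $W$ is a minimal center, then $(W,\Delta_W)$ is a klt pair.
\end{thmA}

Here $W$ may be flat over $V$ or contained in the special fiber. Klt refers to all divisors over $W$, including the vertical ones. The same method applies to fibrations; compare \cite{Amb,FG} in characteristic $0$ and \cite{DS} in characteristic $p$.

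\begin{thmB}[Section \ref{section cbf}]
Let $f\colon X\to Z$ be a morphism of normal integral flat projective $V$-schemes with $f_*\sO_X=\sO_Z$ and $\dim X>\dim Z$. Let $\Delta\ge0$ be such that $-(K_X+\Delta)$ is $f$-ample. Assume that, for sufficiently divisible $s$, the relative cone over $(X,\Delta)$ with respect to $-s(K_X+\Delta)$ is BCM-regular along its vertex. Let $N$ be a $\Q$-Cartier divisor on $Z$ with $f^*N-(K_X+\Delta)$ nef. Then for every ample $H$ on $Z$ and every rational $\varepsilon>0$, there is a klt pair $(Z,\Delta_Z)$ with
\[
N+\varepsilon H\sim_\Q K_Z+\Delta_Z.
\]
In particular, if $-(K_X+\Delta)$ is ample, then $Z$ is log Fano over $V$.
\end{thmB}

The proofs have three steps. First, Bhatt's vanishing theorem \cite{Bha} lets us generate all the maps $\mu$ from global maps whose degree is arbitrarily close to $K_X+\Delta$. These descend to maps from a perfectoid algebra to a cone over $W$. Second, we show that such a map is the trace against an element $t$ that is approximately an anticanonical section over a big Cohen--Macaulay algebra. Unlike a map, $t$ can be raised to powers, and the coordinates of $t^m$ approximate honest sections of $-mK$ on the cone. Third, a convexity argument assembles these sections into one boundary of the correct class.

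We do not remove the term $\varepsilon H$, as \cite{FG} does in characteristic $0$. We do not claim that $(W,\Delta_W)$ is BCM-regular, and we do not treat perfectoid pure pairs outside Setting \ref{setting}.

\section{Definitions and first properties}

\begin{notation}
A \emph{variety} is an integral projective $V$-scheme. It is either flat over $V$ or defined over the residue field $k$. The letters $q$ and $Q$ denote powers of $p$. Let $Z$ be a normal variety with function field $K$. Then $\sO^+$ is the integral closure of $\sO_Z$ in $\overline K$. For a $\Q$-Cartier divisor $E$, we write $\sO^+(E)\subset\overline K$ for the associated invertible $\sO^+$-module. For an ideal $\fra\subset\sO_Z$, we let $\fra^{1/p^\infty}\subset\sO^+$ be the ideal generated by all $p$-power roots of local sections of $\fra$. For $\mu\in\Hom_K(\overline K,K)$ and $b\in\overline K$, we put $\mu b=\mu(b\cdot-)$.

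A \emph{divisorial valuation} is $v=c\cdot\operatorname{ord}_F$, with $c\in\Q_{>0}$ and $F$ a prime divisor on a normal proper birational model. For a rational section $\theta$ of the canonical sheaf, put $a_\theta(v)=c(1+\operatorname{ord}_F\theta)$. If $K_Z=\Div\theta$ and $K_Z+\Gamma$ is $\Q$-Cartier, the log discrepancy is $A_\Gamma(v)=a_\theta(v)-v(K_Z+\Gamma)$. The pair is klt if this is always positive.
\end{notation}

\subsection{Generalities about perfectoid rings}
We use the following standard facts.

\begin{proposition}\label{perfd facts}\
\begin{enumerate}
\item Let $T$ be a normal domain of characteristic $0$ containing $p^{1/p}$, such that Frobenius is surjective on $T/p$. Then the $p$-completion of $T$ is perfectoid \cite[Lemma 3.10]{BMS}.
\item Perfectoid rings are reduced. They are stable under products, $p$-completed tensor products, completion along finitely generated ideals containing $p$, and $p$-completed quotients by compatible systems of $p$-power roots \cite[2.1.3, Proposition 2.1.11]{CS}.
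\item Every perfectoid ring has a $p$-completely faithfully flat perfectoid extension in which all monic polynomials have roots (Andr\'e's lemma, \cite[Theorem 7.14]{BS}).
\end{enumerate}
\end{proposition}

The next lemma is the only part of almost purity that we need.

\begin{lemma}[{cf.\ \cite[Theorem 10.9]{BS}}]\label{idempotent}
Let $C$ be a perfectoid ring and let $\be,h\in C$ satisfy $\be^2=h\be$. Then $j\be\in(h,p^l)C$ for all $j\in\sqrt{hC}$ and all $l\ge1$.
\end{lemma}
\begin{proof}
By Proposition \ref{perfd facts}(3), we may assume that $\be$ and $h-\be$ have compatible systems of $p$-power roots. Let $I_1$ and $I_2$ be the ideals that these two systems generate. Since $C$ is reduced and $\be(h-\be)=0$, we have $I_1(h-\be)=0=I_2\be$. The $p$-completion of $C/(I_1+I_2)$ is perfectoid, hence reduced, and $h$ vanishes in it. So $j\equiv j_1+j_2\pmod{p^l}$ with $j_i\in I_i$. Then $j\be\equiv j_1\be=j_1h\pmod{p^l}$.
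\end{proof}

\subsection{Cartier systems and their centers}
The following notion lets us prove Theorems A and B together.

\begin{definition}\label{def system}
Let $Z$ be a normal flat variety and $N$ a $\Q$-Cartier divisor on $Z$. A \emph{Cartier system of degree $N$} assigns to each $\Q$-Cartier divisor $E$ a subgroup $\sC(E)\subset\Hom_K(\overline K,K)$, subject to three conditions.
\begin{itemize}
\item[(C1)] $\mu(\sO^+(-E))\subset\sO_Z$ for all $\mu\in\sC(E)$.
\item[(C2)] $\sC(E)\cdot H^0(\sO^+(F))\subset\sC(E+F)$.
\item[(C3)] If global sections $y_0,\dots,y_r$ generate $\sO^+(F)$ and $E-rF-N$ is ample, then $\sC(E+F)=\sum_i\sC(E)y_i$.
\end{itemize}
For an ideal $\fra\subset\sO_Z$, put
\[
\fra^\sharp=\sum_{M\text{ Cartier}}\ \sum_{\mu\in\sC(M)}\mu\big(\fra^{1/p^\infty}\big)\cdot\sO_Z(-M)\subset\sO_Z.
\]
The system is \emph{pure} if $\sO_Z^\sharp=\sO_Z$. In that case $\fra\subset\fra^\sharp$ for all $\fra$. The ideal $\fra$ is \emph{compatible} if $\fra^\sharp\subset\fra$. A \emph{center} is an integral closed subscheme whose ideal is compatible.
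\end{definition}

\begin{remark}\label{local}
Let $W$ be a center and $z\in W$ a closed point. After trivializing $M$ near $z$, each $\mu\in\sC(M)$ induces a map from the completion of $\sO^+_z$ to $\widehat\sO_{Z,z}$. The former ring is perfectoid by Proposition \ref{perfd facts}. The ideal of $W$ is compatible with this map in the sense of \cite{Fay}. Likewise, $\mu$ induces a map from the perfectoid ring $(\sO^+_z/I_W^{1/p^\infty})^\wedge$ to $\widehat\sO_{W,z}$.
\end{remark}

\begin{lemma}[{cf.\ \cite[Sections 2 and 5]{Fay}}]\label{basic}
The irreducible components of the zero locus of a compatible ideal are centers. The non-normal locus of a center $W$ is a union of strictly smaller centers.
\end{lemma}
\begin{proof}
Work locally. Let $\p$ be a minimal prime of a compatible ideal $\fra$, and let $f\in\p$. Choose $w\notin\p$ with $wf\in\sqrt\fra$. Then $wf^{1/q}\in\fra^{1/p^\infty}$, so $w\mu(f^{1/q}\sO^+)\subset\fra\subset\p$. Hence $\p$ is compatible.

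The conductor of $\widehat\sO_{W,z}$ is compatible with every map from a perfectoid algebra \cite[Theorem C and Section 2]{Fay}. By Remark \ref{local} and excellence, the preimage in $\sO_Z$ of the conductor of $W$ is compatible. Now apply the first statement.
\end{proof}

\subsection{The Cartier system of a pair}
Let $X$ be a normal flat variety of dimension $d$. For a $\Q$-Cartier divisor $E$, put
\[
\sM_X(E)=\Hom_{\sO_X}\big(\sO^+(-E),\sO_X(K_X)\big)\subset\Hom_K(\overline K,K).
\]
By duality, this is the Matlis dual over $V$ of $H^d_p(\sO^+(-E))$, where $H^i_p$ is cohomology with supports in the special fiber.

Suppose that $\Gamma\ge0$ and that $K_X+\Gamma$ is $\Q$-Cartier. Then $\sO_X(K_X)\sO^+(-E)$ lies in $\sO^+(K_X+\Gamma-E)$. Therefore
\begin{equation*}\tag{$*$}\label{C1}
\mu(\sO^+(-E))\subset\sO_X\quad\text{for all }\mu\in\sM_X(E-K_X-\Gamma).
\end{equation*}
For $M$ Cartier, the values $\mu(1)$ with $\mu\in\sM_X(M-K_X-\Gamma)$ form the module $\mathbf B^0(X,\Gamma;M)\subset H^0(X,M)$ of \cite[Section 4]{BMPa}. We rely on the following known results.

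\begin{theorem}\label{inputs}\
\begin{enumerate}
\item If $E$ is ample, then $H^i_p(\sO^+(-E))=0$ for $i<d$. If $\rho\colon Y\to X$ is a birational morphism of normal varieties, then $R\rho_*(\sO_Y^+/p)=\sO_X^+/p$ \cite{Bha}, \cite[Section 3]{BMPa}.
\item Suppose that $(X,\Gamma)$ is BCM-regular at the closed points of a closed set $T$, and let $G$ be an effective Cartier divisor. Then $(X,\Gamma+\delta G)$ is BCM-regular at those points for $0<\delta\ll1$. Moreover, for $L$ ample and $l\gg0$, the module $\mathbf B^0(X,\Gamma;lL)$ generates $\sO_X(lL)$ along $T$.
\end{enumerate}
\end{theorem}

Part (2) comes from \cite[Theorem B]{BMPb}. The coherent test ideal constructed there is stable under small perturbations. Up to such perturbations, it agrees with the BCM test ideals and with the ideal defined from $\mathbf B^0$ in \cite{HLS}.

For an effective $\Q$-Cartier divisor $D$, put $\sM_X^D(E)=\bigcap_{\delta>0}\sM_X(E+\delta D)$. Taking $D=0$ recovers $\sM_X(E)$.

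\begin{lemma}[cf.\ \cite{HLS}]\label{koszul}
If global sections $y_0,\dots,y_r$ generate $\sO^+(F)$ and $E-rF$ is ample, then $\sM^D_X(E+F)=\sum_i\sM^D_X(E)y_i$.
\end{lemma}
\begin{proof}
Put $\mathcal F(E)=\bigcup_{\delta>0}\sO^+(-E-\delta D)$, so that $\sM_X^D(E)$ is dual to $H^d_p(\mathcal F(E))$. The $y_i$ give an exact Koszul complex
\[
0\to\mathcal F(E+F)\to\mathcal F(E)^{\oplus(r+1)}\to\cdots\to\mathcal F(E-rF)\to0.
\]
As $F$ is nef, Theorem \ref{inputs}(1) shows that every term has $H^i_p=0$ for $i<d$. So the first map is injective on $H^d_p$. Now take Matlis duals.
\end{proof}

\begin{proposition}\label{system of pair}
In Setting \ref{setting}, $\sC(E)=\sM_X^D(E-K_X-\Delta)$ is a pure Cartier system of degree $K_X+\Delta$.
\end{proposition}

The centers in Theorem A are, by definition, the centers of this system.

\begin{proof}
Condition (C1) is \eqref{C1} for $\Gamma=\Delta-D$, condition (C2) is clear, and (C3) is Lemma \ref{koszul}.

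For purity, fix a very ample $L$ and write $B_\delta(l)=\mathbf B^0(X,\Delta-\delta D;lL)$ for $0<\delta\le1$. Apply Lemma \ref{koszul} to generators of $L$ defined on $X$. We get an $l_0$, independent of $\delta$, with $B_\delta(l+1)=H^0(X,L)\cdot B_\delta(l)$ for all $l\ge l_0$. By Theorem \ref{inputs}(2), $B_\delta(l_0)$ therefore generates $\sO_X(l_0L)$.

The modules $B_\delta(l_0)$ decrease as $\delta\to0$. Let $B$ be their intersection. By Chevalley's lemma, $B_\delta(l_0)\subset B+pH^0(X,l_0L)$ for small $\delta$. So $B$ generates $\sO_X(l_0L)$ by Nakayama's lemma.

Finally, $B_\delta(l_0)$ is the annihilator of the kernel of
\[
H^d_p\big(\sO_X(K_X-l_0L)\big)\to H^d_p\big(\sO^+(K_X+\Delta-\delta D-l_0L)\big).
\]
Passing to the colimit in $\delta$ gives $B=\{\mu(1):\mu\in\sC(l_0L)\}$.
\end{proof}

\begin{proposition}[{cf.\ \cite[Theorem B]{Fay}}]\label{lc centers}
In Setting \ref{setting}, every log canonical center of $(X,\Delta)$ is a center.
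\end{proposition}
\begin{proof}
Let $W$ be the center of $v=\operatorname{ord}_F$, where $F\subset Y$, the map $\rho\colon Y\to X$ is birational, and $A_\Delta(v)=0$. By Theorem \ref{inputs}(1), $\sM_X(E)=\sM_Y(\rho^*E)$ for all $E$. Take $\mu\in\sC(M)$ and trivialize $M$ near the generic point of $W$. We have $\operatorname{ord}_FK_Y=v(K_X+\Delta)-1$. It follows that $v(\mu(b))\ge1$ whenever, for some $\delta>0$, every extension of $v$ takes a value at least $\delta v(D)$ on $b$. This applies to every $b\in I_W^{1/p^\infty}$.
\end{proof}

\section{Perfectoid Maps and Log Discrepancies}

In this section, we extract pluri-anticanonical sections from a map out of a perfectoid algebra.

\begin{notation}
Let $(R,\m)$ be a complete Noetherian local domain with perfect residue field of characteristic $p$. Let $K$ be its fraction field and $R^N$ its normalization. For a rational section $\theta$ of the canonical module of $R^N$, put
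\[
\frd_m=R^N(-m\Div\theta),\qquad A_m(v)=a_\theta(v)-\tfrac1mv(\frd_m).
\]
These are the log discrepancies of de Fernex and Hacon \cite{dFH}. They do not depend on $\theta$, and $A_m\le A_{m'}$ when $m$ divides $m'$.
\end{notation}

\begin{theorem}\label{local inequality}
There is a nonzero $g\in R$ with the following property. Let $B$ be a perfectoid $R$-algebra and let $\psi\in\Hom_R(B,R)$. Let $b\in B$ be a $q$-th root of a nonzero $f\in R$, and suppose that $r=\psi(b)\ne0$. Then for $m=Q-1$ with $Q>q$, every divisorial valuation $v$ over $R$ satisfies
\begin{equation}\label{ineq}
A_m(v)\ \ge\ \frac{v(f)}q-v(r)-\frac{v(g)}m .
\end{equation}
\end{theorem}

\begin{proof}[Proof in characteristic $p$]
This case is classical; cf.\ \cite{Sch}. The ring $B$ is perfect, so $\psi$ restricts to a map $R^{1/Q}\to R$. This map extends to the normalization \cite[Exercise 1.2.E(4)]{BK}. By duality, there is $s\in\frd_{Q-1}$ with $\psi(y^{1/Q})\theta=\kappa(sy\theta)$, where $\kappa$ is the trace of the $Q$-th power Frobenius. Since $a_{\kappa(\eta)}(v)\ge a_\eta(v)/Q$ for every form $\eta$, we obtain
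\[
(1-1/Q)\,A_{Q-1}(v)\ge v(f)/q-v(r).
\]
Fix a map $R^{1/p}\to R$ sending $1$ to some $r_0\neq0$. The same computation for this map gives $A_{Q-1}(v)\ge A_{p-1}(v)\ge-2v(r_0)$. So $g=r_0^2$ works.
\end{proof}

For the rest of this section, $R$ has mixed characteristic.

\begin{notation}
Choose a Noether--Cohen normalization $A=W(R/\m)[[x_2,\dots,x_d]]\subset R$, and put $x_1=p$. Let $A_e=A[x_1^{1/p^e},\dots,x_d^{1/p^e}]$, and let $P$ be the $p$-completion of $A_\infty=\bigcup_eA_e$. The $A_e$ are regular and $P$ is perfectoid. Let $F$ and $F_e$ be the fraction fields of $A$ and $A_e$. The module $\Hom_A(A_e,A)$ is freely generated over $A_e$ by
\[
\Phi_e=\Tr_{F_e/F}(-/\partial_e),\qquad\text{where }\partial_e=\prod_ip^ex_i^{1-1/p^e}.
\]
Let $\theta$ be a generator of $\omega_A$, pulled back to every finite extension of $F$. The fractional ideal $\omega=\{\delta\in K:\Tr_{K/F}(\delta R)\subset A\}$ contains $R^N(\Div\theta)$. So $1\in\omega$ and $(R:_K\omega^m)\subset\frd_m$. Let $\fB$ be the $\m$-adic completion of $R^+$, which is perfectoid.

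Let $S$ be a finite $A$-algebra with $S\otimes_AF$ \'etale over $F$. Clearing denominators in the separability idempotent gives $\be=\sum\alpha_i\otimes\beta_i\in S\otimes_AS$ with
\[
(s\otimes1-1\otimes s)\be=0\ \text{ for all }s\in S,\qquad h:=\sum\alpha_i\beta_i\in A\setminus\{0\}.
\]
Then $\be^2=h\be$, and $\sum\Tr(s\alpha_i)\beta_i=hs$ in $S\otimes_AF$. We call $(\be,h)$ a \emph{separability pair} for $S$. We fix one for $R$ and let $g$ be its second entry.
\end{notation}

The next lemma is a form of the discriminant argument that produces test elements \cite[Section 6]{HH}.

\begin{lemma}\label{content}
Let $v$ be a real valuation that is nonnegative on $R^+$ and positive on $\m$. Extend it continuously to $\fB$. Then for every $y\in\fB$,
\[
v(y)+v(g)\ge\inf\{v(\varphi(y)):\varphi\in\Hom_R(\fB,R)\}.
\]
\end{lemma}
\begin{proof}
By \cite{Bha}, $x_1,\dots,x_d$ is a regular sequence on $R^+$. Hence $\fB$ is the completion of a free $A$-module, with basis $(\epsilon_\nu)$ and coordinate functions $\ell_\nu$. Let $(\sum a_i\otimes b_i,g)$ be the separability pair of $R$. The maps $\varphi_\nu(y)=\sum_ia_i\ell_\nu(b_iy)$ are $R$-linear, and $\sum_\nu\varphi_\nu(y)\epsilon_\nu=\sum_ia_ib_iy=gy$.
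\end{proof}

\begin{lemma}\label{trace}
Let $L$ be a finite \'etale $K$-algebra with an $F$-algebra map $F_e\to L$. For $z\in L$ and $v$ divisorial over $R$,
\[
v\big(\Tr_{L/K}(z/\partial_e)\big)+a_\theta(v)\ge\min_ww(z),
\]
where $w$ runs over the extensions of $v$ to the factors of $L$.
\end{lemma}
\begin{proof}
Normalize $v$ to have value group $\Z$. Let $e_w$ be the ramification index of $w$ and $d_w$ its different exponent. Then $a_\theta(w)=a_\theta(v)+(d_w-e_w+1)/e_w\ge a_\theta(v)$.

For $n\in\Z$, we have $v(\Tr y)\ge n$ as soon as $e_ww(y)+d_w\ge e_wn$ for all $w$. By integrality, this gives
\[
v(\Tr y)+a_\theta(v)\ge\min_w\big(w(y)+a_\theta(w)\big).
\]
Take $y=z/\partial_e$. The form $\theta_e=\theta/\partial_e$ generates the canonical module of the regular ring $A_e$. So $a_\theta(w)-w(\partial_e)=a_{\theta_e}(w)\ge a_{\theta_e}(w|_{F_e})\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local inequality} in mixed characteristic]
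We prove \eqref{ineq} for every $m\ge1$.

\emph{Step 1: reductions.} Suppose that $v=\operatorname{ord}_E$ is not centered at $\m$. Choose a normal projective model containing $E$ on which $\m$ and $\frd_m$ become invertible. Then $E$ contains a codimension two point lying over $\m$. Apply embedded resolution for excellent surfaces at this point \cite{Lip}. We get a regular local ring dominating $R$, with parameters $x,z$, in which $E$ is $\{x=0\}$ and the divisors of $r,f,g,\theta,\frd_m$ are supported on $\{xz=0\}$.

Let $v_n$ be the monomial valuation with $v_n(x)=n$ and $v_n(z)=1$. It is divisorial and centered at $\m$. Each term of \eqref{ineq} at $v_n$ is $n$ times the same term at $v$, plus a constant. We may therefore assume that $v$ is centered at $\m$. Fix an extension of $v$ to $R^+$.

Next, replace $B$ by an extension as in Proposition \ref{perfd facts}(3). The map $\psi$ extends by Matlis duality \cite[Section 2]{Fay}. Choosing roots makes $B$ a $P$-algebra. Let $S=R[T]/(T^q-f)$, mapping to $B$ by $T\mapsto b$, and let $(\be=\sum\alpha_i\otimes\beta_i,h)$ be a separability pair for $S$. Fix $n\ge1$ and put $j=h^{1/n}\in R^+$.

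The ideals $J_l=\{y\in R:y\,\omega^m\subset(h^m,p^l)R\}$ decrease, and their intersection lies in $h^m\frd_m$. By Chevalley's lemma, we can fix $l$ with
\begin{equation}\label{chev}
v(J_l)\ge mv(h)+v(\frd_m).
\end{equation}

\emph{Step 2: writing $\psi$ as a trace.} Let $U=\prod_\sigma\fB$, where $\sigma$ runs over the $R$-algebra maps $S\otimes_AA_\infty\to R^+$. This is a perfectoid algebra over $S\otimes_AP$. Apply Lemma \ref{idempotent} in the $p$-completion of $U\otimes_PB$. For some $e$, we get
\begin{equation}\label{almost}
(j\otimes1)\,\be\in(h,p^l)\,(U\otimes_{A_e}B).
\end{equation}
For $\delta\in\omega$, let $\psi_\delta\colon B\to A_e$ be the $A_e$-linear map with $\Phi_e\circ\psi_\delta=\Tr_{K/F}(\delta\psi(-))$. Put
\[
z_\delta=\sum_i\alpha_i\otimes\psi_\delta(\beta_i)\in S\otimes_AA_e.
\]
The map $\delta\mapsto z_\delta$ is $R$-linear, because $\be$ is killed by the diagonal ideal. Let $L=S\otimes_AF_e$ and $t=z_1/h\in L$. Then $z_\delta=h\delta t$.

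For $s\in S$ we have $\Tr_{L/F_e}(sz_\delta)=h\psi_\delta(s)$. Applying $\Phi_e$ gives $\Tr_{L/F}(\delta st/\partial_e)=\Tr_{K/F}(\delta\psi(s))$ for all $\delta\in\omega$. Therefore
\begin{equation}\label{density}
\psi(s)=\Tr_{L/K}(st/\partial_e).
\end{equation}

\emph{Step 3: the element $t$ is nearly anticanonical.} Applying $1\otimes\psi_\delta$ to \eqref{almost} shows that $j\sigma(z_\delta)\in(h,p^l)\fB$ for all $\sigma$ and $\delta$. Fix $\sigma$ and put $y=(j\sigma(z_1))^m$. Let $\varphi\in\Hom_R(\fB,R)$ and $\delta_1,\dots,\delta_m\in\omega$. Clearing the denominators of the $\delta_i$, we see that
\[
\delta_1\cdots\delta_m\,\varphi(y)=\varphi\Big(\prod_{i=1}^mj\sigma(z_{\delta_i})\Big)\in(h^m,p^l)R.
\]
Thus $\varphi(y)\in J_l$. Lemma \ref{content} and \eqref{chev} give $v(y)+v(g)\ge mv(h)+v(\frd_m)$. That is,
\[
v(\sigma(t))\ge\frac{v(\frd_m)-v(g)}m-\frac{v(h)}n .
\]
Every extension of $v$ to a factor of $L$ has the form $v\circ\sigma$. So Lemma \ref{trace}, applied to \eqref{density} with $s=T$, yields
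\[
v(r)+a_\theta(v)\ge\frac{v(f)}q+\frac{v(\frd_m)-v(g)}m-\frac{v(h)}n.
\]
The element $h$ does not depend on $n$. Letting $n\to\infty$ proves \eqref{ineq}.
\end{proof}

\section{Subadjunction}

In this section, we prove the following theorem. Together with Proposition \ref{system of pair}, it gives Theorem A.

\begin{theorem}\label{main}
Let $\sC$ be a pure Cartier system of degree $N$ on $Z$, and let $W$ be a center. For $H$ ample and $\varepsilon>0$ rational, there is an effective $\Q$-divisor $\Delta_W$ with
\[
K_{W^N}+\Delta_W\sim_\Q(N+\varepsilon H)|_{W^N}
\]
such that $W$ is normal and $(W,\Delta_W)$ is klt at every point not lying on a strictly smaller center.
\end{theorem}

Normality is Lemma \ref{basic}. If $W$ is finite over $V$, then $W^N$ is the spectrum of a field or a DVR, and $\Delta_W=0$ works. We exclude this case from now on. Call an effective $\Q$-divisor $\Gamma$ on $W^N$ \emph{admissible} if $K_{W^N}+\Gamma\sim_\Q(N+\varepsilon H)|_{W^N}$.

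\subsection{Passing to a cone}
Since $N$ need not be ample, we use a bigraded cone. Choose positive integers $c,c'$ such that $L_1=c'H+cN$ and $L_2=c'H-cN$ are very ample Cartier divisors. For $u\in\Q^2$, write $uL=u_1L_1+u_2L_2$, and order $\Q^2$ componentwise. Then $N=n_0L$ and $N+\varepsilon H=n_1L$, where $n_0=(\frac1{2c},-\frac1{2c})$ and $n_1=n_0+\frac{\varepsilon}{2c'}(1,1)$. Fix $n\in\Z[1/p]^2$ strictly between $n_0$ and $n_1$ in both coordinates. Put
\[
S=\bigoplus_{u\in\N^2}H^0(Z,uL),\qquad S^+=\bigoplus_{0\le u\in\Z[1/p]^2}H^0(\sO^+(uL)).
\]
Let $\p\subset S$ be the homogeneous prime of $W$. Let $R$ be the completion of $S/\p$ at its homogeneous maximal ideal. It is the product of the graded pieces, so it is a domain. Let $B$ be the completion, along the same ideal, of the quotient of $S^+$ by all $p$-power roots of homogeneous elements of $\p$. The domain $S^+$ is normal and its homogeneous elements have $p$-th roots. So $B$ is a perfectoid $R$-algebra by Proposition \ref{perfd facts}.

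\begin{lemma}\label{descend}
Every $\mu\in\sC(nL)$ induces an $R$-linear map $B\to R$ that sends $b\in S^+_u$ to $\mu(b)|_W$ whenever $u+n\in\Z^2$.
\end{lemma}
\begin{proof}
Both coordinates of $n$ exceed $-1$, so $u+n\in\Z^2$ implies $u+n\in\N^2$. By (C1), we can define an $S$-linear map $S^+\to S$ to be $\mu$ in these degrees and zero in the others.

Let $f\in\p$ have degree $w$, and let $b\in S^+_u$ be such that $w'=w/q+u+n$ lies in $\N^2$. Choose $x\in S_w\setminus\p$. By (C2), $\mu'=\mu\,x^{1/q}b$ lies in $\sC(w'L)$. Since $W$ is a center, $\mu(f^{1/q}b)=\mu'((f/x)^{1/q})$ vanishes along $W$. So the map passes to the quotients, and then to the completions.
\end{proof}

\begin{lemma}\label{generators}
For every ideal $\fra\subset\sO_Z$, the ideal $\fra^\sharp$ is generated by sections of the form $\mu(f^{1/q})$. Here $\mu\in\sC(nL)$, the element $f\in S$ is a homogeneous section of $\fra$, and $n+(\deg f)/q\in\N^2$.
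\end{lemma}
\begin{proof}
At a point $z$, the ideal $\fra^\sharp$ is generated by elements $y\,\mu(f_0^{1/q}b)$. Here $\mu\in\sC(M)$, $y$ is a local equation of $M$, $f_0\in\fra_z$ and $b\in\sO^+_z$. Write $f_0=f/x$, with $f$ a homogeneous section of $\fra$ and $x\in S$ not vanishing at $z$. Choose a homogeneous $x'\in S$ of large degree, not vanishing at $z$, such that $x'ybx^{-1/q}$ is a global section of $\sO^+(uL-M)$ with $n\le u\in\Z[1/p]^2$. By (C2), $x'$ times our generator equals $\mu'(f^{1/q})$ for some $\mu'\in\sC(uL)$.

Now apply (C3) repeatedly, with $F=L_i/Q$ and with $Q$-th roots of generators of $L_i$. This is allowed for $Q\gg0$, because $nL-N$ is ample. It writes $\mu'$ as a sum of terms $\mu''x''^{1/Q}$, with $\mu''\in\sC(nL)$ and $x''\in S$ homogeneous. Each $\mu''\big((x''f^{Q/q})^{1/Q}\big)$ has the required form.
\end{proof}

\subsection{Constructing boundaries}
If $v$ is a valuation over $W$ and $\fra\subset\sO_Z$ is an ideal, we write $v(\fra)$ for $v(\fra\sO_W)$.

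\begin{proposition}\label{boundaries}
There are an effective Cartier divisor $G$ on $W$ and, for all large $m=Q-1$, finite nonempty sets $\sG_m$ of admissible divisors, with the following property. For every ideal $\fra\supsetneq I_W$ there is a $q$ such that, for all large $m=Q-1$,
\[
\max_{\Gamma\in\sG_m}A_\Gamma(v)\ \ge\ \frac{v(\fra)}q-v(\fra^\sharp)-\frac{v(G)}m
\]
for every divisorial valuation $v$ over $W$.
\end{proposition}
\begin{proof}
Let $g\in R$ be as in Theorem \ref{local inequality}. Let $g_0$ be a nonzero homogeneous component of $g$, of degree $\gamma$, and put $G=\Div g_0$. For $v$ divisorial over $W$ and $a\in\Q_{>0}^2$, define a divisorial valuation over $S/\p$ by
\[
v_a\Big(\sum_ur_u\Big)=\min_u\big(\langle a,u\rangle+v(r_u)\big).
\]

We first compute $A_m(v_a)$. The normalization of $\Spec S/\p$ contains, as an open set, the $\mathbb G_m^2$-torsor over $W^N$ attached to $L_1,L_2$. Take the form $\theta=\theta_W\wedge d\log t_1\wedge d\log t_2$, where $t_1,t_2$ are the torus coordinates. Then $a_\theta(v_a)=a_{\theta_W}(v)$, and $\frd_m$ is homogeneous. Choose homogeneous generators of $\frd_m$, of degrees $j_i\in\Z^2$. They restrict to sections of $-mK_{W^N}+j_iL$, whose divisors we call $m\Gamma_i$. Thus $\Gamma_i\ge0$, we have $K_{W^N}+\Gamma_i\sim_\Q(j_i/m)L$, and
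\begin{equation}\label{cone discrepancy}
A_m(v_a)=\max_i\big(A_{\Gamma_i}(v)-\langle a,j_i/m\rangle\big).
\end{equation}

Next we pass to $R$. The map $S/\p\to R$ is regular. So $v_a$ has finitely many divisorial extensions $\hat v$ over $R$, obtained by base change of a model, and $A_m(\hat v)=A_m(v_a)$ for each of them. The valuation ideals of $v_a$ are homogeneous. By flat base change, their extensions to $R$ are the intersections of the valuation ideals of the $\hat v$. Hence some $\hat v$ satisfies $\hat v(g)\le v_a(g_0)=\langle a,\gamma\rangle+v(G)$.

Now choose finitely many generators $r=\mu(f^{1/q})$ of $\fra^\sharp$ as in Lemma \ref{generators}, with a common $q$. Given $v$, pick one with $v(r)=v(\fra^\sharp)$. This value is finite because $\fra\subset\fra^\sharp$. Let $m=Q-1$ be so large that $Q>q$ and $n+\gamma/m\le n_1$. Apply Theorem \ref{local inequality} to the map of Lemma \ref{descend}, and use \eqref{cone discrepancy} and $\deg r=n+(\deg f)/q$. We obtain
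\[
\max_i\big(A_{\Gamma_i}(v)-\langle a,d_i\rangle\big)\ge\beta,
\quad\text{where}\quad d_i=\frac{j_i}m-n_1,\quad\beta=\frac{v(\fra)}q-v(\fra^\sharp)-\frac{v(G)}m.
\]
By continuity, this holds for all real $a\ge0$. The convex hull of the points $(d_i,A_{\Gamma_i}(v))$ therefore meets the set $\{(d,y):d\le0,\ y\ge\beta\}$. Otherwise, a strictly separating hyperplane would contradict the inequality. Hence the rational polytope
\[
\Lambda=\Big\{\lambda\ge0:\sum\lambda_i=1,\ \sum\lambda_id_i\le0\Big\}
\]
is nonempty, and one of its vertices satisfies $\sum\lambda_iA_{\Gamma_i}(v)\ge\beta$. Note that $\Lambda$ depends on neither $v$ nor $\fra$.

For a vertex $\lambda$, write $-\sum\lambda_id_i=(e_1,e_2)$. Fix finite sets of nonzero generators of $L_1|_W$ and $L_2|_W$. Let $\sG_m$ consist of the divisors
\[
\sum_i\lambda_i\Gamma_i+e_1\Div x_1+e_2\Div x_2,
\]
where $\lambda$ is a vertex and $x_1,x_2$ are among these generators. They are all admissible. For a given $v$ we can choose $x_1,x_2$ with $v(x_1)=v(x_2)=0$, which gives the inequality.
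\end{proof}

\subsection{Combining boundaries}
It remains to replace a finite set of boundaries by a single one, without a log resolution or a Bertini theorem. Fix a finite separable surjection $\rho\colon W^N\to\PP$, where $\PP$ is a projective space over $V$ if $W$ is flat, and over $k$ otherwise. In the first case, $\rho$ comes from a homogeneous system of parameters on the special fiber. For the second case, see \cite{Ked}. Let $A_\PP(v)>0$ be the log discrepancy over $\PP$ of the restriction of $v$.

We use a standard bound. If a divisor $\Div y$ on an excellent regular scheme has multiplicity at most $C$ at every point, then the pair with boundary $\frac1C\Div y$ is log canonical. To see this, repeatedly localize at the center of a given valuation and blow it up. Each exceptional divisor has crepant coefficient at most $0$, and multiplicities of strict transforms do not increase. The process ends by \cite[Lemma 2.22]{Kol}.

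\begin{lemma}\label{mix}
Let $\Gamma_1,\Gamma_2$ be admissible and let $\eta>0$. Then there is an admissible $\Gamma$ with $A_\Gamma\ge\max(A_{\Gamma_1},A_{\Gamma_2})-\eta A_\PP$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma_1\ne\Gamma_2$. Write $m(\Gamma_1-\Gamma_2)=\Div h$, so that $h$ is not a root of unity. For $l$ prime to $p$, put
\[
\Gamma=\Gamma_2+\tfrac1{lm}\Div(h^l-1).
\]
This divisor is effective, hence admissible. If $v(h)\ne0$, then $A_\Gamma(v)=\max(A_{\Gamma_1}(v),A_{\Gamma_2}(v))$. If $v(h)=0$, then $A_\Gamma(v)$ is smaller than this maximum by $v(h^l-1)/lm$. It is therefore enough to show that $v(h^l-1)\le CA_\PP(v)$ whenever $v(h)=0$, with $C$ independent of $l$ and $v$.

Adjoin the $l$-th roots of unity and extend $v$. This is an \'etale base change, so it preserves $A_\PP$. Differences of distinct $l$-th roots of unity are units. So $v(h^l-1)=v(h-\zeta)$ for one such root $\zeta$. Let $\chi(T)$ be the minimal polynomial of $h$ over the function field of $\PP$, scaled so that its coefficients are forms of a common degree over $V$ (or $k$). Since $\chi(\zeta)=\chi(\zeta)-\chi(h)$, we have $v(h-\zeta)\le v(\chi(\zeta))$.

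The form $\chi(\zeta)$ has fixed degree, and it is nonzero because $h$ is not a root of unity. In the flat case, its content is also bounded independently of $\zeta$. Indeed, some monomial has as coefficient a nonzero polynomial in $V[T]$. The valuation of this polynomial at a prime-to-$p$ root of unity is constant, with finitely many exceptions. So the multiplicities of $\Div\chi(\zeta)$ are bounded by a constant $C$, and $v(\chi(\zeta))\le CA_\PP(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be as in Proposition \ref{boundaries}, and fix one admissible $\Gamma_0$. The divisor $G_0=K_{W^N}+\Gamma_0-\rho^*K_\PP$ is $\Q$-Cartier. It is effective, being the sum of $\Gamma_0$ and the ramification divisor. By Riemann--Hurwitz,
\begin{equation}\label{reference}
A_{\Gamma_0}(v)\ge A_\PP(v)-v(G_0).
\end{equation}
Choose an ideal $\fra_0\supsetneq I_W$ so small that $v(\fra_0)\ge v(G)+v(G_0)$ for all $v$. Put $\fra_{i+1}=\fra_i^\sharp$. This chain is increasing, so $\fra_l$ is compatible for some $l\ge1$. By Lemma \ref{basic}, the zero locus of $\fra_l$ is a union of centers strictly contained in $W$.

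From now on, let $v$ be centered outside this zero locus, so that $v(\fra_l)=0$. Write $\alpha_m(v)=\max_{\Gamma\in\sG_m}A_\Gamma(v)$. By Proposition \ref{boundaries}, there is one $q$ such that, for all large $m$ and all $i<l$,
\[
v(\fra_i)\le q\Big(\alpha_m(v)+\frac{v(G)}m+v(\fra_{i+1})\Big).
\]
Hence $v(\fra_0)\le C\big(\alpha_m(v)+v(G)/m\big)$, where $C=q+\dots+q^l$ does not depend on $m$. Fix a large $m\ge2C$. Then $2C\alpha_m(v)\ge v(\fra_0)\ge v(G_0)$. Adding \eqref{reference}, we get
\[
\max_{\Gamma\in\sG_m\cup\{\Gamma_0\}}A_\Gamma(v)\ge\frac{A_\PP(v)}{2C+1}.
\]
Apply Lemma \ref{mix} finitely many times, with $\eta$ small. This gives one admissible $\Delta_W$ with $A_{\Delta_W}(v)\ge A_\PP(v)/(4C+2)>0$ for all such $v$.
\end{proof}

\section{A Canonical Bundle Formula}\label{section cbf}

In this section, we prove Theorem B by constructing a Cartier system on the base whose only center is the base itself.

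\begin{proof}[Proof of Theorem B]
Put $J=f^*N-(K_X+\Delta)$, which is nef and $f$-ample. For $s$ sufficiently divisible, consider the relative projective cone
\[
\pi\colon Y=\Proj_Z\Big(\bigoplus_{i\ge0}f_*\sO_X(isJ)\Big)[t]\longrightarrow Z.
\]
Let $\sigma\colon Z\to Y$ be the vertex and let $\Delta_Y$ be the cone over $\Delta$. Let $X_\infty=\{t=0\}$, which is disjoint from $\sigma(Z)$. Locally over $Z$, the complement of $X_\infty$ is the cone in the statement. So $(Y,\Delta_Y)$ is BCM-regular along $\sigma(Z)$.

The divisor $X_\infty$ is $\pi$-ample. It is nef because its normal bundle is $sJ$. Computing on the $\PP^1$-bundle over $X$ that maps birationally to $Y$ gives
\[
K_Y+\Delta_Y\sim_\Q\pi^*N-(1+1/s)X_\infty .
\]
For a $\Q$-Cartier divisor $E$ on $Z$ and $l\in\N$, put $E_l=\pi^*E+lX_\infty-K_Y-\Delta_Y$. The formula shows that $E_l$ is ample whenever $E-N$ is.

Embed $\overline{K(Z)}$ in $\overline{K(Y)}$. By \eqref{C1}, every $\mu\in\sM_Y(E_l)$ maps $\sO_Z^+(-E)$ into $\pi_*\sO_Y(lX_\infty)$. We can restrict such sections along $\sigma$, so we define
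\[
\sC(E)=\bigcup_{l\ge0}\big\{\sigma^*\circ\mu|_{\overline{K(Z)}}:\mu\in\sM_Y(E_l)\big\}.
\]
Conditions (C1) and (C2) are clear, and (C3) follows from Lemma \ref{koszul} on $Y$. Thus $\sC$ is a Cartier system of degree $N$ on $Z$.

Let $G$ be an effective Cartier divisor on $Z$, with local equation $x$ at a point $z$. Apply Theorem \ref{inputs}(2) to $(Y,\Delta_Y+\frac1q\pi^*G)$ for $q\gg0$. We get a Cartier divisor $M$ and a map $\mu\in\sC(M-G/q)$ such that $\mu(1)$ generates $\sO_Z(M)$ at $z$. Choose a Cartier divisor $M'$ and a local generator $y$ of $\sO_Z(M')$ at $z$, such that $yx^{-1/q}$ is a global section of $\sO^+(M'+G/q)$. Then $\mu\,yx^{-1/q}$ lies in $\sC(M+M')$ and sends $x^{1/q}$ to a local generator. Hence $\sO_Z(-G)^\sharp=\sO_Z$ for every $G$. So $\sC$ is pure, and $Z$ is its only center. Theorem \ref{main} with $W=Z$ now gives $\Delta_Z$.

Finally, if $-(K_X+\Delta)$ is ample, take $N=-2\varepsilon H$ with $\varepsilon$ small. Then $-(K_Z+\Delta_Z)\sim_\Q\varepsilon H$ is ample.
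\end{proof}

\end{document}
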